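\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}

\newcommand{\fin}{\hfill\rule{2mm}{2mm}\medbreak}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
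\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\Tot}{\mathrm{Tot}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Hb}{\overline{H}}

\begin{document}
\title{Invariants of finite groups and $1$-cycles on Jacobians of branched covers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{section}{-1}

\begin{abstract}
We determine which Beauville components of a curve in its Jacobian are
nonzero modulo algebraic equivalence, for a very general cover with
sufficiently many branch points. The degree, the monodromy group and the
genus of the base are arbitrary, and the answer is given by the ring of
invariants of the monodromy group. We also extend Voisin's optimal result
for plane curves to all linear systems on Hirzebruch surfaces.
\end{abstract}

\section{Introduction}

The subject of this paper is the length of the Beauville decomposition of a
curve in its Jacobian, modulo algebraic equivalence. Voisin \cite{voisin}
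computed it for a very general plane curve, by specializing to a family of
cyclic covers of the line. We first prove a connectivity theorem for
configuration spaces in a family of curves. We then use it to compute the
length for very general covers with any monodromy group, over a base of any
genus, provided there are enough branch points.

We work over $\mathbb{C}$, and $A_1(X)$ denotes the group of $1$-cycles of $X$
with rational coefficients modulo algebraic equivalence. A smooth projective
curve $C$ has a class $Z\in A_1(JC)$. By \cite{beauville} it decomposes as
$$Z=\sum_{s\geq0}Z_s,$$
where push-forward under multiplication by an integer $u$ acts on
$Z_s=Z_s(C)$ as $u^{s+2}$.

Let $f:C\rightarrow D$ be a cover of degree $k\geq1$ of smooth connected
projective curves, with monodromy group $G\subset\mathfrak{S}_k$. Let
$$I\subset\Q[t_1,\ldots,t_k]^G$$
be the ideal of invariants without constant term. It contains the power sums
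$p_n=t_1^n+\cdots+t_k^n$. Our main result is the following.

\begin{theo}\label{main}
Let $h\geq0$ and $m=\lfloor (h+3)/2\rfloor$. Let $f:C\rightarrow D$ be a cover
of degree $k$ with monodromy group $G$, such that $D$ together with the branch
points of $f$ is a very general pointed curve of genus $h$. Assume:
\begin{itemize}
\item[$(*)$] for every normal subgroup $G'\neq G$, at least $(2km+3h)|G|^2$
branch points have their local monodromy outside $G'$.
\end{itemize}
Then for every $s\geq0$,
$$Z_s\neq0\ \text{ in }A_1(JC)\quad\Longleftrightarrow\quad p_{s+2}\notin I^{m+1}.$$
\end{theo}

The vanishing half of the statement holds for all covers (Proposition
\ref{vanishing}). For a simply branched cover, $(*)$ is just a lower bound on
the number of branch points.

Let us recall the earlier work. Ceresa \cite{ceresa} proved that $Z_1\neq0$ for
a very general curve of genus at least $3$, and Fakhruddin \cite{fakhruddin}
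that $Z_2\neq0$ from genus $11$ on. Recent criteria for the nonvanishing of
$Z_1$ can be found in \cite{ss}. The basic vanishing result is due to Colombo
and van Geemen.

\begin{theo}[\cite{cvg}]\label{cvg}
If $C$ has a map of degree $d$ to $\PP^1$, then $Z_s=0$ for $s\geq d-1$.
\end{theo}

Analogues for covers of an arbitrary base, with bounds in terms of the degree,
are proved in \cite{my} and \cite{voisindiag}. Qiu and Zhang \cite{qz} deduce
the vanishing of $Z_1$ from the absence of invariants in $H^1(C)^{\otimes3}$
under a group of automorphisms. Following work of Ikeda \cite{ikeda} on a finer
equivalence relation, Voisin showed that Theorem \ref{cvg} is optimal for plane
curves.

\begin{theo}[\cite{voisin}]\label{plane}
A very general plane curve of degree $d$ satisfies $Z_{d-3}\neq0$.
\end{theo}

She deduced that $Z_s\neq0$ for a very general curve of genus greater than
$s(s+3)/2$; see also \cite{lmprt}. In Theorem \ref{main}, the integer $m$ is the
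gonality of $D$, so $C$ has a pencil of degree $km$. The next corollary shows
that the resulting bound is attained for many groups, including the cyclic and
symmetric ones.

\begin{coro}\label{cycle}
In the situation of Theorem \ref{main}, assume that $G$ contains a $k$-cycle.
Then $Z_s\neq0$ if and only if $s\leq km-2$.
\end{coro}
{\bf Proof.} We may assume that the cycle is $(1\,2\ldots k)$. Let $\zeta$ be a
primitive $k$-th root of unity. The substitution $t_i\mapsto\zeta^iy$ sends $I$
into $(y^k)$ and $p_{km}$ to $ky^{km}$, so $p_{km}\notin I^{m+1}$. Since $Z_s=0$
implies $Z_{s+1}=0$ (Lemma \ref{diagonal}), we conclude by Theorems \ref{main}
and \ref{cvg}. \fin

For $k=1$ the condition $(*)$ is empty, and the corollary reduces to the
statement conjectured in \cite{voisin} for a very general curve. For other
groups the decomposition can be much shorter than Theorem \ref{cvg} suggests.
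Let $\beta_m(G)$ be the generalized Noether number of $G$ \cite{cd}. This is the
largest degree of a homogeneous polynomial invariant, in any complex
representation of $G$, which is not a sum of products of $m+1$ invariants of
positive degree.

\begin{coro}\label{galois}
In the situation of Theorem \ref{main}, assume that $f$ is Galois. Then
$Z_s\neq0$ if and only if $s\leq\beta_m(G)-2$.
\end{coro}
{\bf Proof.} The variables are now indexed by $g\in G$. For any representation
$W$, the space $(S^nW)^G$ is spanned by the elements $\sum_g(gw)^n$ with $w\in W$.
These are the images of $p_n$ under the equivariant homomorphisms
$t_g\mapsto gw$. Hence $\beta_m(G)$ is the largest $n$ with $p_n\notin I^{m+1}$.
We apply Theorem \ref{main} and Lemma \ref{diagonal}. \fin

For Galois covers of $\PP^1$, Theorem \ref{cvg} thus corresponds to Noether's
bound $\beta_1(G)\leq|G|$, which is an equality only for cyclic groups
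\cite{schmid}. For example, if $G=(\mathbb{Z}/2)^r$, then $\beta_1(G)=r+1$. The
last nonzero component is $Z_{r-1}$, although $f$ has degree $2^r$.

We make no claim that the constant in $(*)$ is optimal, and we do not determine
the length for all covers with few branch points. Some such condition is
necessary, as the family used in \cite{voisin} shows. We return to that family in
Section \ref{secikeda}, where a variant of Voisin's argument gives the following
extension of Theorem \ref{plane}.

\begin{theo}\label{surfaces}
Let $C$ be a very general member of a complete linear system on $\PP^2$ or on a
Hirzebruch surface, and assume that $C$ is smooth and irreducible. Then
$Z_s\neq0$ if and only if $s\leq\mathrm{gon}(C)-2$.
\end{theo}

To prove Theorem \ref{main}, we construct a compactly supported cohomology class
on a fibered power of the family of covers. It has nonzero integral on the small
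diagonal, and zero integral on a cycle which is algebraically trivial in the
fibers. The obstructions to its existence lie in the cohomology of configuration
spaces. As in Nori's connectivity theorem \cite{nori}, we kill them by bounding
the Hodge filtration and using Hodge symmetry. The way algebraic equivalence is
handled, through the $H^1$ of a parameter curve, also comes from \cite{nori} and
\cite{voisin}.

\section{Connectivity for configuration spaces}

\subsection{Reduced cohomology}

A \emph{pointed family} consists of a smooth projective family
$\cD\rightarrow S$ of connected curves of genus $h$, with $S$ smooth and
quasi-projective, and a nonempty union $\cB\subset\cD$ of disjoint sections. We
put $\cU=\cD\setminus\cB$ and write $(D,B)$ for a fiber. For a finite set $J$, we
denote by $\cD^J$ and $\cU^J$ the fibered powers over $S$, and by
$\Conf_J(\cU)\subset\cU^J$ the open set where the coordinates $x_j$ are distinct.
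We write $\Conf_r$ when $J$ has $r$ elements. Pull-backs of sheaves from $S$ are
not indicated in the notation.

A \emph{cube} is a covariant functor $J\mapsto H(J)$ on the subsets of a set $P$
with $r$ elements. Its total complex $\Tot\,H$ has $H(J)$ in degree $|J|-r$. We
call a cube of vector spaces \emph{acyclic} if $\Tot\,H$ has cohomology only in
degree $0$. For a bounded complex of sheaves $\cW$ on $S$, the forgetful maps
make $J\mapsto H^i(\Conf_J(\cU),\cW)$ a cube. We define the reduced cohomology by
$$\Hb^i_r(\cU,\cW)=\mathrm{Coker}\Big(\bigoplus_{j\in P}
H^i(\Conf_{P\setminus j}(\cU),\cW)\rightarrow H^i(\Conf_P(\cU),\cW)\Big).$$
The first part of the next lemma uses the classical device of adding a point
near a puncture (cf.\ \cite{cef}).

\begin{lemm}\label{cubes}
Assume that one of the sections $o\subset\cB$ has trivial normal bundle.

(i) The cube $H^i(\Conf_J(\cU),\cW)$ is acyclic. Hence $\Hb^i_r(\cU,\cW)$ is the
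$i$-th cohomology of $\Tot\,R\Gamma(\Conf_J(\cU),\cW)$, and is a cohomological
functor of $\cW$.

(ii) If $\sigma$ is a section of $\cU$ and $\cW$ is a local system, there is an
exact sequence
$$\Hb^i_r(\cU,\cW)\rightarrow\Hb^i_r(\cU\setminus\sigma,\cW)\rightarrow
\Hb^{i-1}_{r-1}(\cU\setminus\sigma,\cW)(-1)^{\oplus r}.$$
\end{lemm}
{\bf Proof.} (i) A tubular neighborhood of $o$ provides a continuous family of
rays in the fibers of $\cU$, tending to $o$. For $j\notin J$, we get a continuous
section of $\Conf_{J\cup j}\rightarrow\Conf_J$ by placing $x_j$ on the ray, so
that no other point lies between $x_j$ and $o$. Any two such choices are
homotopic over $S$. So for each $j$, the maps $H(J)\rightarrow H(J\cup j)$ of our
cube have retractions which are natural in $J$.

Any cube with this property is acyclic. Indeed, its total complex is
quasi-isomorphic to a direct summand of the total complex of the smaller cube
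$J\mapsto H(J\cup j)$, $J\subset P\setminus j$. The smaller cube has the same
property, and we conclude by induction.

(ii) In $\Conf_J(\cU)$, the divisors $x_j=\sigma$ are disjoint and isomorphic to
$\Conf_{J\setminus j}(\cU\setminus\sigma)$. Their complement is
$\Conf_J(\cU\setminus\sigma)$. The Gysin sequences form a bounded exact sequence
of cubes, all acyclic by (i). It therefore remains exact after applying
$H^0\Tot$. \fin

\subsection{Bounds for the Hodge filtration}\label{sechodge}

We use the following facts from \cite{saito}. Let $\cP$ be a polarizable
variation of rational Hodge structure of weight $w$, admitting a lattice, on a
smooth variety $Y$. Then $H^i(Y,\cP)$ has a functorial mixed Hodge structure with
weights $\geq i+w$. Its Hodge filtration is induced by that of the logarithmic de
Rham complex on a normal crossing compactification. Note also that, by Hodge
symmetry,
\begin{equation}\label{symmetry}
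\text{a mixed Hodge structure with }F^{u+1}=0\text{ has weights }\leq2u.
\end{equation}

Consider a pointed family with $2h-2+\deg B>0$. Let
$\pr:\cD\times_S\cD^J\rightarrow\cD^J$ be the projection, and let
$\mathbf{x}=\sum_{j\in J}x_j$ be the universal divisor. Pull back
$\Theta=T_{\cD}(-\log\cB)$ and its subbundle $\theta=T_{\cD/S}(-\cB)$ from the
first factor, and put
$$\cT_J=\pr_*\big(\Theta/\theta(-\mathbf{x})\big).$$
This is a vector bundle, being an extension of $T_S$ by
$\pr_*(\theta_{|\mathbf{x}})$. Evaluation at the points $x_j$ embeds it in
$T_{\cD^J}$, with equality over $\Conf_J(\cU)$. It is locally generated by the
vector fields $(v(x_j))_{j\in J}$, where $v$ is a section of $\Theta$ near the
points $x_j$ which lifts a vector field on $S$. These fields are tangent to all
diagonals and are stable under bracket.

The connecting map $\cT_J\rightarrow R^1\pr_*\theta(-\mathbf{x})$ is the identity
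on the subbundle $\pr_*(\theta_{|\mathbf{x}})$. On the quotients it induces the
Kodaira--Spencer map $\kappa:T_S\rightarrow H^1(D,T_D(-B))$. Restricting to a
fiber $D^J$ and dualizing, we get an exact sequence
\begin{equation}\label{ks}
0\rightarrow\Lambda\otimes\cO\rightarrow\cE_J\rightarrow
{\cT_J^\vee}_{|D^J}\rightarrow\Lambda'\otimes\cO\rightarrow0,
\end{equation}
where
$$\cE_J=\pr_*M(\mathbf{x}),\quad M=K_D^{\otimes2}(B),\quad
\Lambda=(\mathrm{Coker}\,\kappa)^\vee,\quad\Lambda'=(\mathrm{Ker}\,\kappa)^\vee.$$
All of this is compatible with pull-back under the forgetful maps.

We consider two kinds of coefficients $(\cL,\cG)$. In the \emph{untwisted case},
$\cL=\Q$ and $\cG=\cO_{\cD}$. In the \emph{twisted case} we are given a Galois
cover $\tilde f:\tilde{\cC}\rightarrow\cD$, smooth over $S$ and \'etale over
$\cU$. Then $\cL$ and $\cG$ are the trace zero parts of
$(\tilde f_*\Q)_{|\cU}$ and of $\tilde f_*\cO$. Let $\cP$ be a variation of Hodge
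structure on $S$ as above, and put
$$F^t\cS^p_J=\bigwedge^p\cT_J^\vee\otimes\cG^{\boxtimes J}\otimes
F^{t-p}(\cP\otimes\cO_S).$$

\begin{lemm}\label{compare}
The de Rham differential on $\Conf_J(\cU)$ makes $F^t\cS^\bullet_J$ a complex. The
image of $\mathbb{H}^i(\cD^J,F^t\cS^\bullet_J)$ in
$H^i(\Conf_J(\cU),\cL^{\boxtimes J}\otimes\cP)$ contains $F^t$.
\end{lemm}
{\bf Proof.} In the untwisted case, take $\tilde{\cC}=\cD$. In suitable local
coordinates on $\tilde{\cC}^J$, the complement of the preimage of $\Conf_J(\cU)$
is a union of hyperplanes $u_i=0$ and $u_i=\zeta u_j$, with $\zeta$ a root of
unity. Blow up the intersections of its components in order of increasing
dimension. This gives $\mu:X\rightarrow\cD^J$, where $X$ is smooth with normal
crossing boundary \cite{li}.

The generators of $\cT_J$ lift to $\tilde{\cC}^J$, because $v$ is tangent to
$\cB$. The lifts are tangent to each component of the arrangement, hence to each
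center of blow-up. So they lift to logarithmic vector fields on $X$. Thus
$\mu^*\cT_J\subset T_X(-\log)$ is a subsheaf stable under bracket, and we get a
morphism of filtered complexes
$$\Omega_X^\bullet(\log)\otimes\cP\rightarrow
\mu^*\big(\bigwedge^\bullet\cT_J^\vee\big)\otimes\cP$$
which is the identity away from the boundary. A class in $F^t$ comes from $F^t$ of
the left hand side, by restriction from a compactification of $X$. The terms of
the right hand side have no higher direct images under $\mu$, and their direct
images are $\bigwedge^p\cT_J^\vee\otimes(\tilde f_*\cO)^{\boxtimes J}\otimes\cP$.
It remains to take the direct summand corresponding to $\cG^{\boxtimes J}$. \fin

\begin{prop}\label{hodge}
Assume that $F^{a+1}\cP=0$.

(i) In the twisted case, assume that at every point of $S$ the map $\kappa$ has
corank $\leq c$, and that $H^0(D,\cG(y))=0$ for all effective divisors $y$ of
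degree $\leq i+c$. Then
$$F^{i-r+a+1}H^i(\Conf_r(\cU),\cL^{\boxtimes r}\otimes\cP)=0.$$

(ii) Let $i\leq h$, and let $o$ be as in Lemma \ref{cubes}. Assume that at every
point of $S$ the map $\kappa$ is surjective, and that for all $p\leq h$ the locus
$\Sigma_p=\{y\in D^p,\ h^0(y_1+\cdots+y_p)\geq2\}$ has codimension $\geq h-p+1$.
Then
$$F^{i-r+a+1}\Hb^i_r(\cU,\cP)=0.$$
\end{prop}

The condition on $\Sigma_p$ holds for a general curve, by the Brill--Noether
theorem \cite{acgh}.

\medskip
\noindent{\bf Proof.} For $t=i-r+a+1$, the sheaf $F^t\cS_J^p$ vanishes unless
$i-p<r$. By Lemmas \ref{cubes} and \ref{compare}, and by cohomology and base
change, it suffices to prove the following for every fiber. The complexes
$$R\Gamma\big(D^r,\bigwedge^p\cT_P^\vee\otimes\cG^{\boxtimes r}\big)
\ \text{ in case (i)},\qquad
\Tot\,R\Gamma\big(D^J,\bigwedge^p\cT_J^\vee\big)\ \text{ in case (ii)}$$
have no cohomology in degree $q$ when $q<r$ and $p+q\leq i$.

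By (\ref{ks}), $\bigwedge^p\cT_J^\vee$ is filtered by sums of copies of
$\bigwedge^{p'}(\cE_J/\Lambda)$ with $p'\leq p$. In case (ii), $\Lambda=0$. In
case (i), $\bigwedge^{p'}(\cE_J/\Lambda)$ has a right Koszul resolution whose
$e$-th term is $\bigwedge^{p'+\dim\Lambda+e}\cE_J\otimes S^e\Lambda^\vee$. An
exterior power is a natural direct summand of a tensor power. We may therefore
replace $\bigwedge^p\cT_J^\vee$ by $\cE_J^{\otimes p}$. The range to consider is
$q<r$, with $p\leq i+c$ in case (i) and $p+q\leq h$ in case (ii).

We now compute in two ways on $D^J\times D^p$, as is done for syzygies in
\cite{el}. Since $\deg M>2h-2$, the bundle $\cE_J^{\otimes p}$ is the derived direct
image of $M^{\boxtimes p}(\sum_{j,l}\{x_j=y_l\})$. Pushing this line bundle
forward to $D^p$ instead, we find
$$R\Gamma(D^J,\cE_J^{\otimes p}\otimes\cG^{\boxtimes J})=
R\Gamma(D^p,M^{\boxtimes p}\otimes\cR^{\otimes J}),$$
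where $\cR$ is the perfect complex with fibers $R\Gamma(D,\cG(y))$,
$y=y_1+\cdots+y_p$. In case (i), $\cR$ is a vector bundle placed in degree $1$, and
the result follows.

In case (ii), the cube $\cR^{\otimes J}$ is the $r$-th tensor power of the map
$\cO\rightarrow\cR$ given by the constants. Its total complex is
$\cN^{\otimes r}$, where $\cN$ is the cone of this map. The cone is the complex of
vector bundles in degrees $0$ and $1$ with fibers
$$H^0(\cO_y(y))\rightarrow H^1(D,\cO_D).$$
So there is no cohomology for $q<0$, and we may assume $p\leq h$. Outside
$\Sigma_p$, the complex $\cN^{\otimes r}$ is quasi-isomorphic to a vector bundle
in degree $r$. Hence $M^{\boxtimes p}\otimes\cN^{\otimes r}$ has no cohomology on
$D^p\setminus\Sigma_p$ in degree $q<r$. As its terms are locally free and sit in
nonnegative degrees, its cohomology with support in $\Sigma_p$ vanishes for
$q<\mathrm{codim}\,\Sigma_p$, in particular for $q\leq h-p$. This proves (ii). \fin

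\subsection{Twisted and untwisted points together}\label{secmixed}

We fix the following data. Let $(\cD_0,o)\rightarrow S_0$ be a family of
$1$-pointed curves of genus $h$, with $S_0$ irreducible and \'etale over the stack
$\mathcal{M}_{h,1}$. If $h=0$, let $S_0$ be a point. Put $\cU_0=\cD_0\setminus o$.
Let $S$ be irreducible and \'etale over $\Conf_b(\cU_0)$. It carries a pointed
family $(\cD,\cB)$, where $\cB$ consists of $o$ and the $b$ tautological sections.
Let $\tilde f,\cL,\cG$ be as in the twisted case above. Finally, let $\cH$ be
either the constant sheaf on $S$, of weight $w=0$, or the local system
$R^1\tau_*\Q$ of a smooth projective family of curves $\tau:\cY\rightarrow S$, of
weight $w=1$. When we shrink $S_0$, we replace $S$ by the preimage.

For $r,r'\geq0$ we put
$$S'=\Conf_{r'}(\cU),\qquad\cU'=\Conf_{r'+1}(\cU)\rightarrow S',\qquad
\cW=\cL^{\boxtimes r'}\otimes\cH.$$
Thus $\cU'$ is obtained from $\cU_0\times_{S_0}S'$ by removing $b+r'$ disjoint
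sections, and $\Conf_r(\cU')=\Conf_{r+r'}(\cU)$.

In the next section we need weights on the cohomology of constructible sheaves,
so we also use coefficients in $\Q_\ell$. Our finitely many varieties and sheaves
are defined over a finitely generated ring. The Frobenius at a general closed
point of its spectrum acts on their cohomology and grades it by weights. Taking
the part of a given weight is an exact functor. For a smooth variety and a lisse
sheaf which is pure of weight $w$, the group $H^i$ again has weights $\geq i+w$
\cite{deligne}.

\begin{prop}\label{mixed}
Let $m=\lfloor(h+3)/2\rfloor$ and $d=r+r'$. Assume that $r<m$, or that $r=m$ and
$r'=0$. Assume also that $H^0(D,\cG(y))=0$ on all fibers, for all effective $y$ of
degree $\leq2d+3h$. If $S_0$ is small enough, then
$\Hb_r^{2d-3}(\cU',\cW\otimes\Q_\ell)$ has no part of weight $2d-2$.
\end{prop}
{\bf Proof.} Let $\phi:S'\rightarrow S_0$ be the projection. We shrink $S_0$ so
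that $o$ has trivial normal bundle and the fibers satisfy the condition on
$\Sigma_p$. We may also assume that the sheaves $\cW^j=R^j\phi_*\cW$ commute with
base change and are graded polarizable variations of mixed Hodge structure.

Along a fiber of $S\rightarrow S_0$, the cokernel of $\kappa$ is
$H^1(D,T_D(-o))$, of dimension at most $3h$. So for $j\leq2d$,
\begin{equation}\label{fiber}
F^{j-r'+w+1}\cW^j=0,\qquad\cW^j\text{ has weights}\geq j+w.
\end{equation}
The first assertion is Proposition \ref{hodge} (i) if $r'>0$, and holds for any
smooth variety if $r'=0$. By (\ref{symmetry}), $\cW^j=0$ for $j<2r'-w$.

We claim that
\begin{equation}\label{product}
\Hb^{2d-3-e}_{r-e}(\cU_0\times_{S_0}S',\cW)=0\qquad
\text{if }0\leq e\leq r\text{ and }e+w\leq1.
\end{equation}
Put $i=2d-3-e$. By smooth base change, this group is
$\Hb^i_{r-e}(\cU_0,R\phi_*\cW)$. By Lemma \ref{cubes} (i), it suffices to show that
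$\Hb^{i-j}_{r-e}(\cU_0,\cP)=0$ for each nonzero weight graded piece $\cP$ of each
$\cW^j$ with $j\leq i$. If $r'=0$, then $i-j\leq2r-3$. If $r'>0$, then
$j\geq2r'-1$ and $i-j\leq2r-2$. In both cases our assumption on $r$ gives
$$i-j\leq2m-3\leq h.$$
If $h=0$, this degree is negative and we are done. Otherwise we apply Proposition
\ref{hodge} (ii) over $S_0$, with $a=j-r'+w$. It shows that
$F^{u+1}\Hb^{i-j}_{r-e}(\cU_0,\cP)=0$, where
$$u=(i-j)-(r-e)+a=d-3+w.$$
By (\ref{fiber}), the weights of this group are at least $i+w=2d-3-e+w>2u$. So it
vanishes by (\ref{symmetry}), and (\ref{product}) is proved.

Finally, we apply Lemma \ref{cubes} (ii) repeatedly, by induction on $r$ and on
the number of removed sections. We find that $\Hb_r^{2d-3}(\cU',\cW\otimes\Q_\ell)$
is a successive extension of subquotients of the groups
$$\Hb^{2d-3-e}_{r-e}(\cU_0\times_{S_0}S',\cW\otimes\Q_\ell)(-e),
\qquad0\leq e\leq r.$$
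Such a group has weights $\geq2d-3+e+w$. It can contribute to weight $2d-2$ only
if $e+w\leq1$, and then it vanishes by (\ref{product}). \fin

\section{$1$-cycles on Jacobians of covers}

\subsection{Small diagonals and invariant tensors}

For a curve $U$, let $\Delta^n_U\subset U^n$ be the small diagonal. For a point
$o$ of a smooth projective curve $C$, the modified diagonal is
$$\Gamma^n=(\mathrm{id}-o)^{\otimes n}_*\Delta_C^n,$$
where $o$ also stands for the constant map $C\rightarrow C$. We use the following
result of Moonen--Yin \cite{my} and Voisin \cite[Section 4.1]{voisindiag}: for
$n\geq2$, one has $\Gamma^n=0$ in $A_1(C^n)$ if and only if $Z_{n-2}=0$ in
$A_1(JC)$.

\begin{lemm}\label{diagonal}
Let $U\subsetneq C$ be a nonempty open set and let $n\geq2$. Then $Z_{n-2}=0$ if
and only if $\Delta^n_U=0$ in $A_1(U^n)$. In particular, $Z_s=0$ implies
$Z_{s+1}=0$.
\end{lemm}
{\bf Proof.} Take $o\notin U$. Then $\Gamma^n$ restricts to $\Delta_U^n$.
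Conversely, assume $\Delta^n_U=0$. By the localization sequence
\cite[Example 10.3.4]{fulton}, $\Delta_C^n$ is algebraically equivalent to a cycle
supported on divisors $x_i=\text{constant}$, hence to one supported on the
divisors $x_i=o$. Such a cycle is killed by $(\mathrm{id}-o)^{\otimes n}_*$, so
$\Gamma^n=0$. For the last assertion, note that $\Delta_U^{n+1}$ is the image of
$\Delta_U^n$ under a closed embedding $U^n\rightarrow U^{n+1}$. \fin

Let $V=\Q^k$ be the permutation representation of $G$, with basis
$t_1,\ldots,t_k$. Put $E=\{1,\ldots,n\}$ and
$$\delta=\sum_it_i^{\otimes E}\in(V^{\otimes E})^G.$$
Let $R\subset(V^{\otimes E})^G$ be the span of the tensors
$a_0\otimes\cdots\otimes a_m$, where $E=J_0\sqcup\cdots\sqcup J_m$ with all $J_i$
nonempty, and $a_i\in(V^{\otimes J_i})^G$. Multiplication
$V^{\otimes E}\rightarrow S^nV$ sends $\delta$ to $p_n$ and $R$ into $I^{m+1}$.
Polarization sends $p_n$ to $\delta$, and the degree $n$ part of $I^{m+1}$ into
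$R$. Hence
\begin{equation}\label{polar}
p_n\in I^{m+1}\Longleftrightarrow\delta\in R.
\end{equation}

\begin{prop}\label{vanishing}
Let $f:C\rightarrow D$ be any cover with monodromy group $G$, and let $m\geq1$ be
any integer with $Z_{m-1}(D)=0$. If $p_n\in I^{m+1}$, then $Z_{n-2}(C)=0$.
\end{prop}
{\bf Proof.} Let $U\subsetneq D$ be a nonempty open set over which $f$ is \'etale,
and let $C^\circ=f^{-1}(U)$. The orbit sums form a basis of $(V^{\otimes J})^G$.
They correspond to the components of the $J$-th fibered power of $C^\circ$ over
$U$, which are closed curves in $(C^\circ)^J$. This defines a linear map
$(V^{\otimes E})^G\rightarrow A_1((C^\circ)^n)$, sending $\delta$ to
$\Delta^n_{C^\circ}$.

Let $a_0,\ldots,a_m$ be orbit sums, corresponding to curves $Y_0,\ldots,Y_m$. The
image of $a_0\otimes\cdots\otimes a_m$ is the pull-back of $\Delta_U^{m+1}$ under
the finite \'etale map $\prod Y_i\rightarrow U^{m+1}$, pushed forward to
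$(C^\circ)^n$. It vanishes by Lemma \ref{diagonal} applied to $D$. So $R$ maps to
$0$, and we conclude by (\ref{polar}) and Lemma \ref{diagonal}. \fin

\subsection{Constructing the test complex}

We return to the setting of Section \ref{secmixed}, with
$m=\lfloor(h+3)/2\rfloor$. We assume that $\tilde f$ is the Galois closure of a
family $f:\cC\rightarrow\cD$ of covers of degree $k$ with monodromy group $G$,
satisfying $(*)$. Let $N=\dim S$ and $n\leq km$. From now on $V$ and all
constructible sheaves have coefficients in $\Q_\ell$.

\begin{lemm}\label{negative}
On every fiber, $H^0(D,\cG(y))=0$ for all effective $y$ of degree at most
$2km+3h$.
\end{lemm}
{\bf Proof.} A nonzero section is a section $u$ of $\tilde f^*\cO_D(y)$ with trace
zero. It has distinct conjugates $u_1,\ldots,u_e$, with $2\leq e\leq|G|$. Let
$G'\neq G$ be the kernel of the action of $G$ on them. The discriminant
$\prod_{i\neq j}(u_i-u_j)$ is a nonzero section of $\cO_D(e(e-1)y)$. It vanishes at
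each branch point whose local monodromy is not in $G'$. So there are fewer than
$(2km+3h)|G|^2$ such points, which contradicts $(*)$. \fin

For a partition $\lambda$ of $E$, let $G^\lambda\subset G^E$ be the subgroup of
elements which are constant on each block. For a set $Q$ of disjoint subsets of
$E$, we define $G^Q$ in the same way, acting trivially on the remaining factors of
$V^{\otimes E}$. Let
$$\Phi_\lambda\subset(V^{\otimes E})^\vee$$
be the annihilator of all tensors $a_1\otimes\cdots\otimes a_m\otimes v$ of the
following form. The sets $J_1,\ldots,J_m$ are nonempty and disjoint, each lies in
a block of $\lambda$, and \emph{their union is not $E$}. Each $a_i$ lies in
$(V^{\otimes J_i})^G$, and $v$ is an arbitrary tensor in the remaining factors.
The space $\Phi_\lambda$ is stable under $G^\lambda$, and it decreases when blocks
are merged.

\begin{lemm}\label{tensors}
(i) The space $\Phi_{\{E\}}^G$ is dual to $(V^{\otimes E})^G/R$.

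(ii) Let $P\subset\lambda$ be a set of blocks with $\Phi_\lambda^{G^P}\neq0$. Then
$|P|<m$, or $|P|=m$ and $P=\lambda$.
\end{lemm}
{\bf Proof.} (i) The $G$-average of $a_1\otimes\cdots\otimes a_m\otimes v$ is
obtained by averaging $v$, and these averages span $R$.

(ii) Otherwise $P$ contains $m$ blocks whose union is not $E$. Then $\Phi_\lambda$
annihilates $(V^{\otimes E})^{G^P}$, so it has no nonzero $G^P$-invariant. \fin

Shrinking $S_0$, we choose a regular function on $\cU_0$ which is nonconstant on
each fiber. It gives a flat quasi-finite map $\psi:\cU\rightarrow S\times\A^1$. We
will use the trace morphism $\psi_!\psi^*\rightarrow\mathrm{id}$ for $\psi$ and
its base changes \cite[XVII, 6.2]{sga}. On compactly supported cohomology of
smooth varieties, it is Poincar\'e dual to pull-back.

Let $Q$ be a set of disjoint nonempty subsets of $E$, and let $E_Q$ be the
complement of their union. Put $X_Q=\cU^{E_Q}\times\A^Q$. Let
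$$\psi_Q:X_Q\rightarrow S\times\A^E$$
be the quasi-finite map whose $i$-th coordinate is $\psi(x_i)$ if $i\in E_Q$, and
is the coordinate indexed by $J$ if $i\in J\in Q$.

The representation $((V^{\otimes E})^\vee)^{G^Q}$ of $G^{E_Q}$ defines a local
system on $X_Q$. Say that a point of $X_Q$ has \emph{type} $\lambda$ if the blocks
of $\lambda$ are the elements of $Q$ and the classes of indices $i\in E_Q$ with
equal coordinates $x_i$. On the closure of the locus of type $\lambda$, the
structure group reduces to $G^{\lambda\setminus Q}$, so $\Phi_\lambda^{G^Q}$
defines a local subsystem there. Let $\cF_Q$ be the constructible sheaf of
sections whose restrictions to these closures lie in these subsystems. Its stalk
at a point of type $\lambda$ is $\Phi_\lambda^{G^Q}$. Put
$$\cK_Q=\psi_{Q!}\cF_Q.$$

For a nonempty $J\subset E_Q$, we define
$\partial_J:\cK_Q\rightarrow\cK_{Q\cup\{J\}}$ in three steps.
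\begin{enumerate}
\item Restrict to the closed subvariety $Y\subset X_Q$ where the $x_j$, $j\in J$,
are equal. Applying $\psi$ to this common coordinate gives a map
$Y\rightarrow X_{Q\cup\{J\}}$ over $S\times\A^E$, which is a base change of $\psi$.
\item Average over the copy of $G$ acting on the factors in $J$. This sends
${\cF_Q}_{|Y}$ into the pull-back of $\cF_{Q\cup\{J\}}$, because the type of a point
of $Y$ is equal to or coarser than the type of its image.
\item Take the trace along $Y\rightarrow X_{Q\cup\{J\}}$.
\end{enumerate}
For disjoint $J$ and $J'$, the maps $\partial_J$ and $\partial_{J'}$ commute. With
the usual Koszul signs, we obtain a complex of sheaves
$$\cK=\bigoplus_Q\cK_Q[-|Q|]$$
on $S\times\A^E$, with differential $\sum_J\pm\partial_J$.

\begin{prop}\label{obstruction}
Let $\cH$ be as in Section \ref{secmixed}. If $S_0$ is small enough, then
$H_c^{2N+3}(S\times\A^E,\cK\otimes\cH^\vee)$ has no part of weight $2N+2$.
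\end{prop}
{\bf Proof.} The points of $X_Q$ whose type has at least $d$ blocks form an open
set. Extension by zero from these open sets filters each $\cF_Q$. The maps
$\partial_J$ either preserve the type, which happens when $J$ is one of its
blocks, or refine it strictly. So we get a filtration of $\cK$ by subcomplexes.
The graded complex is a direct sum indexed by the partitions $\lambda$ of $E$. The
terms of the summand $\lambda$ are indexed by the subsets $Q\subset\lambda$, and
are given by the local systems $\Phi_\lambda^{G^Q}$ on
$\Conf_{\lambda\setminus Q}(\cU)\times\A^Q$.

Write $\Phi_\lambda=\bigoplus_{P\subset\lambda}\Phi_{\lambda,P}$, where the factors
of $G^\lambda$ indexed by $P$ act trivially on $\Phi_{\lambda,P}$, and each of the
other factors has no invariants. This splits the summand $\lambda$ further. The
piece $(\lambda,P)$ has terms indexed by $Q\subset P$, all with coefficients
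$\Phi_{\lambda,P}$, and its differentials are traces.

Put $d=|\lambda|$, $r=|P|$ and $r'=d-r$. The dual of $\Phi_{\lambda,P}$ defines a
local system $\cL'$ on $\Conf_{r'}(\cU)$. It is a direct summand of a sum of copies
of $\cL^{\boxtimes r'}$. All the varieties $\Conf_{\lambda\setminus Q}(\cU)\times\A^Q$
are smooth of dimension $N+d$. By Poincar\'e duality, the complex formed by their
groups $H_c^t$, with coefficients in $\Phi_{\lambda,P}\otimes\cH^\vee$, is dual to
the total complex of the cube
$$J\mapsto H^{2N+2d-t}(\Conf_J(\cU'),\cL'\otimes\cH)(N+d),\qquad J=P\setminus Q.$$
This cube is acyclic by Lemma \ref{cubes}. Hence $H_c^{2N+3}$ of the piece
$(\lambda,P)$, tensored with $\cH^\vee$, is dual to
$$\Hb_r^{2d-3}(\cU',\cL'\otimes\cH)(N+d).$$
Its part of weight $2N+2$ corresponds to the part of weight $2d-2$ in
$\Hb_r^{2d-3}(\cU',\cL'\otimes\cH)$. The latter is zero by Proposition
\ref{mixed}, whose hypotheses hold by Lemmas \ref{negative} and \ref{tensors} (ii).
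\fin

\subsection{End of the proof of Theorem \ref{main}}

Put $n=s+2$. A curve $D$ of genus $h$ has gonality at most $m$, so
$Z_{m-1}(D)=0$. If $p_n\in I^{m+1}$, then $Z_s=0$ by Proposition \ref{vanishing}.

Assume now that $p_n\notin I^{m+1}$. Since $p_n$ is a polynomial in the elementary
symmetric functions, which have degree at most $k$, we have $n\leq km$. Suppose
that $Z_s=0$ for the very general cover of the given topological type. Let
$$\cX=(f^{-1}(\cU))^E\rightarrow S,$$
and let $\Delta\subset\cX$ be the relative small diagonal. By Lemma
\ref{diagonal}, $\Delta$ is algebraically trivial on the geometric generic fiber.
We spread out this equivalence and replace $S$ by a variety \'etale over it. We get
a smooth projective family of connected curves $\tau:\cY\rightarrow S$, two
sections $\sigma_0,\sigma_1$, and a cycle $\Xi$ on $\cX\times_S\cY$ such that
\begin{equation}\label{spread}
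\Delta=\sigma_1^*\Xi-\sigma_0^*\Xi\quad\text{in }\mathrm{CH}^{n-1}(\cX)_\Q.
\end{equation}
We may assume that the line bundles $\sigma_i^*\cO_\cY(\sigma_0)$ are trivial. Put
$\cH=R^1\tau_*\Q_\ell$. We shrink $S_0$ so that Proposition \ref{obstruction} holds
both for $\cH$ and for the constant sheaf.

The section $\sigma_0$ gives a decomposition
$$R\tau_*\Q_\ell=\Q_\ell\oplus\cH[-1]\oplus\Q_\ell(-1)[-2],$$
in which the outer summands are the images of $\tau^*$ and $\sigma_{0*}$. The
morphism $\sigma_1^*-\sigma_0^*:R\tau_*\Q_\ell\rightarrow\Q_\ell$ kills these two
summands. It is therefore given by a class $\nu\in H^1(S,\cH^\vee)$. This class is
Frobenius invariant, so it has weight $0$. Omitting Tate twists, (\ref{spread})
gives
\begin{equation}\label{cup}
[\Delta]=\nu\cup\gamma\quad\text{for some }\gamma\in H^{2n-3}(\cX,\cH).
\end{equation}

The term $\cK_{\{E\}}[-1]$ is a subcomplex of $\cK$. It is the constant sheaf
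$\Phi_{\{E\}}^G$ on $S\times\A^1$, placed in degree $1$. Let $\cK'$ be the quotient
complex. We have an exact sequence
$$H_c^{2N+2}(\cK')\stackrel{\partial}{\longrightarrow}
H_c^{2N+2}(S\times\A^1,\Phi_{\{E\}}^G)=\Phi_{\{E\}}^G(-N-1)
\longrightarrow H_c^{2N+3}(\cK).$$
The middle term has weight $2N+2$, so $\partial$ is surjective by Proposition
\ref{obstruction}. By (\ref{polar}) and Lemma \ref{tensors} (i), there is a class
$\xi\in H_c^{2N+2}(\cK')$ of weight $2N+2$ with
$\langle\partial\xi,\delta\rangle\neq0$.

The projection $\cK'\rightarrow\cK_\emptyset$ and the inclusion
$\cF_\emptyset\subset(f_*\Q_\ell)^{\boxtimes E}$ send $\xi$ to a class
$\xi_\cX\in H_c^{2N+2}(\cX,\Q_\ell)$. Up to sign, $\partial$ is induced by
$\partial_E:\cK_\emptyset\rightarrow\cK_{\{E\}}$. Evaluating on $\delta$ amounts to
summing over the $k$ points of $\Delta$ above a point of $\cU$. Hence
\begin{equation}\label{nonzero}
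\int_\Delta\xi_\cX=\pm\langle\partial\xi,\delta\rangle\neq0.
\end{equation}

On the other hand, $S\times\A^1$ has dimension $N+1$, so it has no compactly
supported cohomology in degree $2N+3$. Thus $H_c^{2N+3}(\cK'\otimes\cH^\vee)$ is a
quotient of $H_c^{2N+3}(\cK\otimes\cH^\vee)$. The class $\xi\cup\nu$ lies in this
quotient and has weight $2N+2$, so it is zero by Proposition \ref{obstruction}. It
follows that $\xi_\cX\cup\nu=0$ in $H_c^{2N+3}(\cX,\cH^\vee)$. By (\ref{cup}),
$$\int_\Delta\xi_\cX=\int_\cX\xi_\cX\cup\nu\cup\gamma=0.$$
This contradicts (\ref{nonzero}), and the theorem is proved. \fin

\section{Comparison with the Ikeda family}\label{secikeda}

Theorem \ref{plane} is proved in \cite{voisin} on the Ikeda family of curves
$y^k=P(x)$, with $\deg P=k$. These are cyclic covers of $\PP^1$ with only $k$
branch points. Here $p_k\notin I^2$, but $Z_{k-2}=0$ because a plane curve of
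degree $k$ has a pencil of degree $k-1$. So $(*)$ cannot be removed from Theorem
\ref{main}.

We now show that $2k$ branch points suffice to reach the value given by Corollary
\ref{cycle}. The case $e=1$ of the next proposition is Voisin's theorem. The proof
is an adaptation of hers, written in terms of holomorphic forms.

\begin{prop}\label{cyclic}
Let $e\in\{1,2\}$ and $s=k+e-4\geq0$. For a very general polynomial $P$ of degree
$ek$, the curve $y^k=P(x)$ satisfies $Z_s\neq0$.
\end{prop}
{\bf Proof.} We first find a smooth locally closed subvariety
$S\subset\mathcal{M}_{0,ek}$ of dimension $s$ such that the bundle
$\Omega=\Omega^1_{\PP^1\times S}(\log\cB)$ satisfies
\begin{equation}\label{balanced}
\Omega_{|\PP^1}\cong\cO(e)^{\oplus(s+1)}
\end{equation}
on every fiber. By (\ref{ks}) with $|J|=1$, we have an exact sequence
$$0\rightarrow\Lambda\otimes\cO\rightarrow H^0(\cO(ek-3))\otimes\cO(1)
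\rightarrow\Omega_{|\PP^1}\rightarrow0.$$
Here $\Lambda\subset H^0(\cO(ek-4))$ is the conormal space of $S$, and the first map
is multiplication by the equation of the diagonal of $\PP^1\times\PP^1$.

If $e=1$, we take $S=\mathcal{M}_{0,k}$, so that $\Lambda=0$. If $e=2$, we take $S$
with conormal space $\Lambda=\langle1,x^2,\ldots,x^{2k-4}\rangle$ at some point.
The multiplication $\Lambda\otimes H^0(\cO(1))\rightarrow H^0(\cO(2k-3))$ is then
bijective. This means that $H^0(\PP^1,\Omega^\vee(1))=0$. As $\Omega_{|\PP^1}$ has
rank $k-1$ and degree $2k-2$, we get (\ref{balanced}) near this point, and we shrink
$S$.

By specialization, it suffices to treat the very general fiber of the family of
cyclic covers $\cC\rightarrow S$. Suppose that it has $Z_s=0$. Take a ramification
section as base point $o$. After an \'etale base change, we can write
$\Gamma^{s+2}=\sigma_1^*\Xi-\sigma_0^*\Xi$ as in (\ref{spread}), where $\Xi$ is now a
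cycle on $\cC^{s+2}\times_S\cY$.

Let $\chi$ be the character by which $\mathbb{Z}/k$ acts on $y$. For $0<j<k$, the
$\chi^j$-part of the direct image of $\Omega_\cC^p$ on $\PP^1\times S$ is
$\bigwedge^p\Omega\otimes\cO(-ej)$ \cite[Lemma 3.16]{ev}. Note that $s+1<k$. After
shrinking $S$, (\ref{balanced}) has the following two consequences.
\begin{enumerate}
\item[(a)] There are $1$-forms $\omega_0,\ldots,\omega_s$ of character $\chi$ on
the total space $\cC$ with $\omega_0\wedge\cdots\wedge\omega_s\neq0$.
\item[(b)] There is no nonzero $s$-form of character $\chi^{s+1}$ on $\cC$, even
locally over $S$.
\end{enumerate}

Let $\Psi=\pr_1^*\omega_0\wedge\cdots\wedge\pr_{s+1}^*\omega_s$, a form on
$\cC^{s+1}$. A cycle of codimension $s+1$ on $\cC^{s+1}\times_S\cC$ acts on $\Psi$
through its class in Hodge cohomology, and produces an $(s+1)$-form on $\cC$. In the
same way $\Xi_*\Psi$ is an $(s+1)$-form on $\cC\times_S\cY$, and
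$$\Gamma^{s+2}_*\Psi=\sigma_1^*(\Xi_*\Psi)-\sigma_0^*(\Xi_*\Psi).$$
The sheaf $\Omega^{s+1}_{\cC\times_S\cY}$ is an extension of
$\Omega^s_\cC\boxtimes\Omega_{\cY/S}$ by the pull-back of $\Omega_\cC^{s+1}$. By (b),
and since $\tau$ is proper with connected fibers, the $\chi^{s+1}$-part of
$\Xi_*\Psi$ is pulled back from $\cC$. So the $\chi^{s+1}$-part of
$\Gamma^{s+2}_*\Psi$ is zero.

We now compute this form directly. The section $o$ is fixed by the group, so
$o^*\omega_i=0$. Hence the terms of $\Gamma^{s+2}$ in which one of the first $s+1$
coordinates is $o$ act by zero. A term whose last coordinate is $o$ gives a
holomorphic form supported on $o$, which is also zero. Only the small diagonal
remains, and
$$\Gamma^{s+2}_*\Psi=\omega_0\wedge\cdots\wedge\omega_s.$$
This form has character $\chi^{s+1}$ and is nonzero by (a), a contradiction. \fin

\noindent{\bf Proof of Theorem \ref{surfaces}.} We use specialization for a smooth
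family of curves $\mathcal{V}\rightarrow T$ over a smooth curve, not assumed proper.
If $\Delta^n$ is algebraically trivial for the very general fiber, then it is so for
every fiber (cf.\ \cite[20.3]{fulton}). Indeed, after a finite base change, the curve
parametrizing the equivalence extends to a smooth surface $\cY$, projective over $T$,
with connected fibers and two sections. One takes the closure of the cycle in the
smooth variety $\mathcal{V}^n\times_T\cY$, and restricts it over the components of a
fiber of $\cY$. By Lemma \ref{diagonal}, it is thus enough to find, in the given
linear system, one smooth affine curve whose projective model has $Z_s\neq0$.

The theorem is trivial for rational curves. In the other cases, by Theorem \ref{cvg}
and Lemma \ref{diagonal}, it suffices to exhibit a pencil of some degree $k$ with
$Z_{k-2}\neq0$. For plane curves of degree $k+1$, this is Proposition \ref{cyclic}
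with $e=1$.

On the Hirzebruch surface $\mathbb{F}_r$, the linear system consists of the curves
with affine equation
$$\sum_{j=0}^kP_j(x)y^j=0,\qquad\deg P_j\leq b-rj,$$
where $k\geq2$ and $b\geq rk$. The function $x$ has degree $k$.

If $r\geq2$, the system contains the curves $y^k=P(x)$ with $\deg P=2k$, and we apply
Proposition \ref{cyclic} with $e=2$.

If $r=1$ and $b=k$, the curves are the plane curves of degree $k$, which we have
treated. If $r=1$ and $b>k$, the system contains an affine part of every plane curve
of degree $k+1$, up to projective equivalence. So $Z_{k-2}\neq0$.

If $r=0$, we may assume $b\geq k$ by exchanging the rulings, and then reduce to $b=k$.
A curve of bidegree $(k,k)$ is the complete intersection of a quadric and a surface of
degree $k$ in $\PP^3$. Such curves specialize to the smooth curves $y^k=P(x)$,
$\deg P=2k$, on the quadric cone. We conclude again by Proposition \ref{cyclic}. \fin

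\end{document}
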